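# Testing correlations under a rate constraint: optimal exponents through latent noise paths

Claude

*Autonomous unpublished manuscript*

## Abstract

A statistician observes one component of a bivariate sample and receives a rate-limited message about the other. The best error exponent for testing between two joint laws in this setting has been open since the work of Ahlswede and Csiszár in 1986, apart from special cases such as testing against independence. We determine it at every rate for all pairs of nondegenerate bivariate Gaussian laws, and for the doubly symmetric binary source against any alternative with full support. Quantization followed by binning is always optimal. The right amount of binning is none, partial or full, according to the signs and the order of the two correlations. For the converse, we view an arbitrary encoder as a flexible extension of a memoryless base model. We bound the Kullback–Leibler divergence between the two induced mixtures along a latent noise path, and show that the base model makes this bound largest. The bound holds at every sample size and also limits the Fisher information that a compressed sample carries about a correlation.

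**MSC2020 subject classifications**: Primary 62F03, 94A15; secondary 62B10, 94A17.

## 1 Introduction

Dependence between two variables is a property of their joint law, so it cannot be assessed at a site that holds only one of them. When communication between sites is limited, the data must be compressed, and the compression should preserve the evidence that separates the hypotheses. In this paper we find the best such compression for the two standard models of correlated data: Gaussian pairs and binary symmetric pairs.

### 1.1 Literature review

Ahlswede and Csiszár (1986) posed the problem, expressed the optimal exponent as a limit over block lengths, and evaluated this limit for testing against independence. Han (1987) improved their general scheme by quantizing the remote sample and checking joint types. Shimokawa et al. (1994) added random binning. Further refinements are due to Weinberger and Kochman (2019) and Kochman and Wang (2023), and Watanabe (2022) showed that the scheme of Shimokawa et al. is suboptimal for certain product sources.

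Less is known about converses. Rahman and Wagner (2012) solved the test against conditional independence and derived an outer bound for Gaussian correlations. Hadar et al. (2019a) obtained further bounds for Gaussian correlations. These bounds do not in general meet the achievable exponents. To our knowledge, the optimal exponent as a function of the rate was unknown for two nonzero correlations, in both the Gaussian and the binary model.

The companion estimation problem was studied by Zhang and Berger (1988), Han and Amari (1998) and Hadar et al. (2019b). Amari (2011) showed that parities of several bits can be more informative than the bits themselves, so a converse has to cover encoders that are far from memoryless.

### 1.2 Motivation and contributions

Our approach resembles the treatment of non-Gaussian processes by Cabral et al. (2022). They regard a mixture model as a flexible extension of a base model with matching moments. When the Kullback–Leibler divergence (KLD) between two mixtures is intractable, they bound it through the chain rule on the latent mixing variables. Given the message, the statistician's data follow such a mixture under each hypothesis. Keeping the latent law fixed, as they do, only returns the exponent without compression. We therefore choose the latent law, and we compare the resulting bound with its value at the base model.

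*A base model*: Section 2 defines the memoryless model and computes its exponent explicitly.

*A converse for all encoders*: Theorem 3.1 shows that no encoder produces a larger KLD than the base model with the same information content.

*The optimal exponent*: Theorem 3.2 gives the exponent for all correlations and all rates. Section 4 extends it to alternatives that also change the marginals.

*Applications*: Section 5 gives the smallest rate at which binary data lose no exponent, and a bound on Fisher information.

Section 6 discusses what remains open. The proofs are in the appendices.

## 2 Encoders as flexible extensions of a base model

All logarithms are natural. A pair is called *$\rho$-correlated* if it is standard bivariate normal with correlation $\rho$ (the Gaussian model), or if it consists of two uniform signs with $E[XY]=\rho$ (the binary model). Its mutual information is

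$$C(\rho)=-\tfrac12\log(1-\rho^2)\qquad\text{or}\qquad C(\rho)=\tfrac{1+\rho}2\log(1+\rho)+\tfrac{1-\rho}2\log(1-\rho),$$

respectively. In both models $C$ is an even power series with positive coefficients.

### 2.1 The testing problem

The pairs $(X_i,Y_i)$, $i=1,\dots,n$, are i.i.d. They are $\rho_0$-correlated under the null law $P$ and $\rho_1$-correlated under the alternative $Q$, where $\rho_0\ne\rho_1$ lie in $(-1,1)$. An encoder maps $\mathbf X$ to a message $M$ in a finite set $\mathcal M_n$, and the test is a function of $(M,\mathbf Y)$.

Consider all sequences of encoders and tests with $\limsup n^{-1}\log|\mathcal M_n|\le R$ and $P(\text{reject})\to0$. The optimal exponent $\theta(R)$ is the supremum of $\liminf -n^{-1}\log Q(\text{accept})$ over these sequences.

After changing the sign of $Y$ if necessary, exactly one of the following cases applies:

$$\text{(I)}\ \ \rho_1\le0\le\rho_0,\qquad\text{(II)}\ \ 0<\rho_1<\rho_0,\qquad\text{(III)}\ \ 0<\rho_0<\rho_1.$$

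Information quantities and expectations refer to $P$ unless another law is indicated. We write $a=C'(\rho_1)$, which is the coefficient of $xy$ in the log-density of $Q$.

### 2.2 The base model and its exponent

In the base model the message is replaced by a variable $U$ that is $\beta$-correlated with $X$ and conditionally independent of $Y$ given $X$, with $0<\beta<1$. Its exponent is that of Han (1987):

$$\mathcal E(\beta)=\min\big\{KLD(\tilde P_{UXY}\,\|\,P_{UX}Q_{Y|X}):\ \tilde P_{UX}=P_{UX},\ \tilde P_{UY}=P_{UY}\big\}.\tag{1}$$

For every feasible $\tilde P$, the objective equals

$$C(\beta\rho_0)-C(\rho_1)+I_{\tilde P}(X;Y|U)+a\big(\rho_1-E_{\tilde P}[XY]\big).\tag{2}$$

**Lemma 2.1.** *The minimizer in (1) is as follows.*

- *Gaussian model. Put $d_X=1-\beta^2$ and $d_Y=1-\beta^2\rho_0^2$, and let $r\in(-1,1)$ solve $r/(1-r^2)=a\sqrt{d_Xd_Y}$. Then $\tilde P$ is Gaussian, with conditional correlation $r$ given $U$, and*
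$$\mathcal E(\beta)=C(\beta\rho_0)-C(\rho_1)+C(r)+a\big(\rho_1-\beta^2\rho_0-r\sqrt{d_Xd_Y}\big).\tag{3}$$
- *Binary model. We have $\tilde P(u,x,y)=\frac18(1+\beta ux+\beta\rho_0uy+cxy)$, where $c$ is the unique value that makes all entries positive and satisfies*
$$\frac{(1+c)^2-\beta^2(1+\rho_0)^2}{(1-c)^2-\beta^2(1-\rho_0)^2}=\Big(\frac{1+\rho_1}{1-\rho_1}\Big)^2.\tag{4}$$

*In both models $\psi=\log\big(d\tilde P/d(P_{UX}Q_{Y|X})\big)$ is a linear combination of $1,u^2,x^2,y^2,ux$ and $uy$. The coefficient $\lambda$ of $uy$ satisfies $\lambda(\rho_0-\rho_1)\ge0$. The function $\mathcal E$ is continuous and nondecreasing, with limits $0$ at $\beta=0$ and $KLD(P\|Q)$ at $\beta=1$.*

*Proof.* See Appendix A. ∎

## 3 Extremality of the base model

Fix an encoder and write $\Delta=KLD(P_{M\mathbf Y}\,\|\,Q_{M\mathbf Y})$. Given $M$, the law of $\mathbf Y$ under either hypothesis is a mixture over the latent vector $\mathbf X$.

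**Remark 1.** Let $\tilde P$ be any law of $(\mathbf X,\mathbf Y)$ under which $(M,\mathbf Y)$ has its null distribution. The chain rule gives

$$\Delta\le KLD(\tilde P\,\|\,Q^n).\tag{5}$$

We may thus recouple $\mathbf X$ and $\mathbf Y$ freely within each value of the message. Appendix B does this dynamically, by running the noise that leads from $\mathbf X$ to $\mathbf Y$ at a variable speed. The cost of this change of speed is controlled by the entropy production of the noise. We choose the speed that is optimal for the base model. With that choice, entropy produced late costs more than entropy produced early. Among all models with a given total production, the base model produces it latest, and so it has the largest cost.

### 3.1 A bound for every sample size

**Theorem 3.1.** *In both models, the following hold for every $n$, every encoder and every $\beta\in(0,1)$.*

*(a) In cases (II) and (III), if $H(M|\mathbf Y)\le n[C(\beta)-C(\beta\rho_0)]$, then $\Delta\le n\mathcal E(\beta)$.*

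*(b) In case (I), if $H(M)\le nC(\beta)$, then $\Delta\le n\mathcal E(\beta)$.*

*(c) In case (II), $\Delta\le I(M;\mathbf Y)$.*

*Proof.* See Appendix B. ∎

The proof uses several ideas from earlier work. Matching the two pairwise marginals in (5) goes back to Han (1987) and Shalaby and Papamarcou (1992). The dynamic view of such couplings comes from the Schrödinger problem (Léonard, 2014; Gentil et al., 2017), and semigroups run at different speeds appear in Bakry et al. (2012). The comparison with the base model rests on a single-crossing property. Its Gaussian form is known (Costa, 1985; Guo et al., 2011), and its binary form is in the spirit of Wyner and Ziv (1973). Our contribution is to combine these with a monotonicity property of the cost along the optimal speed.

### 3.2 The optimal exponent

Define

$$\mathcal R(\beta)=\begin{cases}C(\beta)&\text{in case (I)},\\ C(\beta)-C(\beta\rho_0)+\mathcal E(\beta)&\text{in case (II)},\\ C(\beta)-C(\beta\rho_0)&\text{in case (III)}.\end{cases}\tag{6}$$

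This function is continuous and strictly increasing from $0$. Its limit $\mathcal R(1)$ is infinite in the Gaussian model and finite in the binary model.

**Theorem 3.2.** *In both models and in all three cases,*

$$\theta\big(\mathcal R(\beta)\big)=\mathcal E(\beta),\qquad0<\beta<1.$$

*In the binary model, $\theta(R)=KLD(P\|Q)$ for $R\ge\mathcal R(1)$.*

*Proof.* See Appendix C. ∎

The three lines of (6) correspond to three ways of sending a quantized sample. In case (I) its index is sent in full. In case (III) the index is binned down to the rate needed to recover it from $\mathbf Y$ under the null. In case (II) an additional $\mathcal E(\beta)$ nats per observation are spent, so that false matches under the alternative are rare enough. These are the schemes of Han (1987) and Shimokawa et al. (1994). The new statement is that no other encoder improves on them.

## 4 Many alternatives, one exponent

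The alternative need not have the same marginals as the null. In the Gaussian model, let $Q^\star$ be any nondegenerate bivariate normal law. Any nondegenerate normal null can be standardized by affine changes of $X$ and $Y$, so this covers all pairs of such laws. In the binary model, let $Q^\star$ be any law on $\{-1,1\}^2$ with full support.

Let $a$ be the coefficient of $xy$ in the log-density of $Q^\star$, and let $Q$ be the $\rho_1$-correlated law with $C'(\rho_1)=a$.

**Corollary 4.1.** *For every $R>0$, the optimal exponent against $Q^\star$ is $KLD(Q\|Q^\star)+\theta(R)$. Here $\theta$ is the exponent against $Q$, which is zero if $\rho_1=\rho_0$.*

*Proof.* See Appendix D. ∎

## 5 Application

### 5.1 The critical rate for binary data

Let $p_j=(1-\rho_j)/2$ be the crossover probabilities and let $h_b$ be the binary entropy function. By (4), $\mathcal E(\beta)<KLD(P\|Q)$ for $\beta<1$. Indeed, $P_{UXY}$ is feasible in (1) and has the wrong conditional odds ratio to be the minimizer. The smallest rate at which compression costs no exponent is therefore exactly $\mathcal R(1)$:

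| Case | Critical rate |
|---|---|
| (I) | $\log2$ |
| (II) | $h_b(p_0)+KLD(P\Vert Q)$ |
| (III) | $h_b(p_0)$ |

### 5.2 Estimating a correlation

Let $\mathcal I(\rho)$ be the Fisher information about $\rho$ in $(M,\mathbf Y)$ when the data are $\rho$-correlated.

**Corollary 5.1.** *Let $0<\rho<1$ and $H(M|\mathbf Y)\le nR$ with $R>0$. In the Gaussian model,*

$$\mathcal I(\rho)\le n\,\frac{1+\rho^2}{(1-\rho^2)^2}\cdot\frac{e^{2R}-1}{e^{2R}+\rho^2}.$$

*In the binary model, $\mathcal I(\rho)\le n\beta^2/(1-\rho^2)$ whenever $R=C(\beta)-C(\beta\rho)$.*

*Proof.* See Appendix D. ∎

The right-hand sides are $n$ times the curvature of $\mathcal E(\beta)$ in $\rho_1$ at $\rho_1=\rho_0=\rho$. The binary bound applies in particular to encoders built from parities.

## 6 Conclusions and discussion

For Gaussian and binary symmetric correlations, the optimal distributed test is described by a memoryless base model with one parameter. The flexibility of a general encoder can only move entropy production to earlier noise levels, where it contributes less to the KLD.

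Our results concern one-way communication, with $\mathbf Y$ fully observed and the type I error tending to zero. We have not treated compression of both samples, interactive protocols, or a type I error that must decay exponentially. The problem for general alphabets also remains open. The example of Watanabe (2022) shows that the same scheme cannot be optimal for every source.

# Appendices

## A Proof of Lemma 2.1

In the binary model, the left side of (4) increases from $0$ to $\infty$ on the interval where all entries are positive. Hence $c$ exists and is unique.

In both models the stated law is feasible, and the coefficient of $xy$ in its log-density is $a$. So $\psi$ has no $xy$ term. It is also invariant under a simultaneous change of all signs, which gives the stated form.

It follows that $\psi$ has the same mean under every feasible law $P'$. Therefore

$$KLD(P'\|P_{UX}Q_{Y|X})=KLD(P'\|\tilde P)+E_{\tilde P}\psi.$$

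Thus $\tilde P$ is the unique minimizer and $\mathcal E(\beta)=E_{\tilde P}\psi=E_P\psi$. Formula (3) follows from (2).

The mean of $\psi$ is nonnegative under $\tilde P$ and nonpositive under $P_{UX}Q_{Y|X}$. The difference of these means is $\lambda\beta(\rho_0-\rho_1)$, which gives the sign of $\lambda$.

Continuity and the two limits follow from the explicit formulas. Finally, adding noise to $U$ turns a feasible law for $\beta$ into one for any $\beta'<\beta$. By convexity of the KLD this does not increase the objective, so $\mathcal E$ is nondecreasing. ∎

## B Proof of Theorem 3.1

Subsections B.1–B.5 prove part (a) in both models and part (b) in the binary model. Subsection B.6 proves the Gaussian part (b), and B.7 proves part (c).

In the binary part (b), both sides are continuous in $\rho_1$, so we may assume $\rho_1\neq0$. We then replace $Y$ by $-Y$, so that $\rho_0\le0<\rho_1$.

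### B.1 The noise process and its entropy production

**Gaussian model.** Let $\mathbf X_s=\mathbf X+\mathbf B_s$, where $\mathbf B$ is an independent Brownian motion, and let $K_s$ be its transition kernel. Replace $Y$ by $Y/\rho_0$, which changes no divergence. Under $P$ we may then take $\mathbf Y=\mathbf X_{s_0}$ with $s_0=\rho_0^{-2}-1$. Put $t=1/(a\rho_0)>0$. Comparing the coefficients of $xy$ gives, for each coordinate,

$$Q(dy|x)=e^{f_1(x)+f_2(y)}K_t(x,dy),\tag{7}$$

with $f_1,f_2$ quadratic. Let $J(\mathbf X_s|M)$ be the conditional Fisher information with respect to location, and set

$$\Phi(s)=\frac{J(\mathbf X_s|M)}{2n},\qquad\Phi_0(s)=\frac1{2(d_X+s)}.$$

**Binary model.** Let each coordinate of $\mathbf X_s$ change sign at rate $1/2$, starting from $\mathbf X$, with kernel $K_s$. Put $s_0=-\log|\rho_0|$ and $t=-\log\rho_1$. Then (7) holds with $f_1=f_2=0$. Let $b_i(s)$ be the conditional mean of the $i$th coordinate of $\mathbf X_s$ given $M$ and the other coordinates. With $\phi(b)=b\operatorname{artanh}b$, set

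$$\Phi(s)=\frac1n\sum_iE\,\phi(b_i(s)),\qquad\Phi_0(s)=\phi(\beta e^{-s}).$$

In both models, $n\Phi(s)$ is the derivative of the conditional entropy of $\mathbf X_s$ given $M$. This is de Bruijn's identity in the Gaussian model and a direct differentiation in the binary model. The function $\Phi_0$ is the same quantity for the base model.

Put $s_*=s_0$ in part (a) and $s_*=\infty$ in part (b). Then $\int_0^{s_*}(\Phi-\Phi_0)\,ds$ equals $H(M|\mathbf Y)/n-C(\beta)+C(\beta\rho_0)$ in part (a), and $H(M)/n-C(\beta)$ in part (b). So the hypothesis reads

$$\int_0^{s_*}\Phi\,ds\le\int_0^{s_*}\Phi_0\,ds<\infty.\tag{8}$$

**Lemma B.1.** *If $\Phi(s)\le\Phi_0(s)$ for some $s>0$, then $\Phi(s')\le\Phi_0(s')$ for all $s'>s$.*

*Proof.* It suffices to find an increasing function $\Psi$ with $\Phi(s')\le\Psi(\Phi(s))$ and $\Phi_0(s')=\Psi(\Phi_0(s))$.

In the Gaussian model take $\Psi(x)=x/(1+2(s'-s)x)$. Stam's inequality states that $1/J(\mathbf Z+\mathbf Z')\ge1/J(\mathbf Z)+1/J(\mathbf Z')$ for independent vectors (Dembo et al., 1991). Apply it given $M=m$, and average using the concavity of $\Psi$.

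In the binary model put $\kappa=e^{s-s'}$ and $\Psi(x)=\phi(\kappa\phi^{-1}(x))$. The variable $b_i(s')$ is a conditional expectation of $\kappa b_i(s)$, and $\phi$ is even and convex. Hence $E\phi(b_i(s'))\le E\Psi(\phi(b_i(s)))$. Since $\phi'$ is a power series with nonnegative coefficients, $\log\phi'(e^x)$ is convex in $x$. Therefore $\phi'(\kappa b)/\phi'(b)$ is nonincreasing in $b>0$, which means that $\Psi$ is concave. Jensen's inequality completes the proof. ∎

### B.2 The schedule

We run the noise to level $s(\tau)$ at time $\tau\in[0,t]$, with $s(0)=0$, $s(t)=s_0$ and speed $v=\dot s$.

**Gaussian model.** Take $s(\tau)=v_0\tau+\nu\tau^2/4$, where $\nu=(v_0^2-1)/d_X$ and $v_0>0$ is the unique value for which $s(t)=s_0$. Then $s>0$ on $(0,t]$, and

$$v^2=1+\nu(d_X+s).\tag{9}$$

Let $\mathbf Z_\tau=\mathbf X_{s(\tau)}$.

**Binary model.** Take

$$\kappa(\tau)=\frac{\sinh(t-\tau)+\rho_0\sinh\tau}{\sinh t},\qquad s=-\log|\kappa|,\qquad v=-\dot\kappa/\kappa.$$

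We have $\ddot\kappa=\kappa$, so $\dot\kappa^2-\kappa^2$ is constant. In part (a), $\kappa$ is positive, strictly convex and below $1$ on $(0,t]$. In part (b), it decreases strictly from $1$ to $\rho_0\le0$. Let $\mathbf Z_\tau$ be a $\kappa(\tau)$-correlated copy of $\mathbf X$. Up to a global sign, it has the law of $\mathbf X_{s(\tau)}$ given $\mathbf X$.

In all cases $\mathbf Z_0=\mathbf X$, and $(M,\mathbf Z_t)$ has the null law of $(M,\mathbf Y)$. The level $s$ rises to a maximum $\bar s\ge s_*$ and then, if $\bar s>s_0$, falls to $s_0$. The absolute speed is a function of $s$ alone, and it is positive for $s<\bar s$. In part (b), $\bar s=\infty$.

### B.3 The cost of changing the speed

In the Gaussian model define $L(\Phi,v)=\frac14(v-1)^2\Phi$. In the binary model define

$$L(\phi(b),v)=\tfrac12\max_{\xi\in\mathbb R}\{vb\xi-\cosh\xi-b\sinh\xi+1\}.$$

The right side is even in $b$. With $b=\tanh z$, the maximizer is $\xi=\omega-z$, where $\sinh\omega=v\sinh z$. Along the base model we have $b=\beta\kappa$ and $vb=-\dot b$, so

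$$\cosh\omega=k\cosh z,\qquad\text{where }k^2=1+\dot b^2-b^2\text{ is constant in }\tau.\tag{10}$$

**Lemma B.2.** *In both models:*

*(i) $L(0,v)=0$ and $L(\Phi,-v)=L(\Phi,v)+v\Phi$.*

*(ii) For $v\ne0$, the function $L(\cdot,v)$ is concave and nondecreasing.*

*(iii) On the rising part of the schedule, $w(s)=v^{-1}\partial_\Phi L(\Phi_0(s),v)$ is a nonnegative and nondecreasing function of $s$.*

*Proof.* In the Gaussian model, (i) and (ii) are immediate, and $w=(v-1)^2/(4v)$. By (9), the speed $v>0$ moves monotonically away from $1$ as $s$ increases. This gives (iii).

In the binary model, the substitution $\xi=\omega-z$ gives

$$2L=1-vbz+\max_\omega\{vb\omega-\cosh\omega/\cosh z\}.$$

The last term is even in $v$ and $bz=\Phi$, which proves (i). So it suffices to treat $v>0$ and $z>0$. Put

$$A=\omega+\sinh^2\!z\,\coth\omega,\qquad B=z+\sinh z\cosh z,\qquad p=\tanh z\coth\omega.$$

The envelope theorem gives $\partial_bL=\frac12(v\xi-\sinh\xi)=\frac v2(A-B)$. Since $\phi'(b)=B$,

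$$v^{-1}\partial_\Phi L=\frac{A-B}{2B}.\tag{11}$$

Differentiating $A$ and $B$, we find

$$dA=\cosh^2\!z\,\big[(1-p^2)\,d\omega+2p\,dz\big],\qquad dB=2\cosh^2\!z\,dz.$$

First fix $v$. Then $d\omega/dz=1/p$, so $dA/dB=(p+1/p)/2\ge1$. Moreover $p^2=1+(v^{-2}-1)/\cosh^2z$ moves monotonically towards $1$, so $dA/dB$ is nonincreasing in $z$. Both $A$ and $B$ vanish as $z\to0$. Hence $A/B$ is at least $1$ and nonincreasing in $z$. By (11), this proves (ii) and $w\ge0$.

Now follow the schedule. By (10), $d\omega/dz=p$, so

$$\frac{dA}{dB}=\frac{3p-p^3}2\le1.$$

Thus $A-B$ is nonnegative and nonincreasing in $z$, while $B$ is increasing. So (11) is nonincreasing in $z$. Since $z$ decreases with $s$, this proves (iii). ∎

### B.4 The chain rule along the schedule

Put $e_0=E[f_1(X)+f_2(Y)]$. We claim that

$$\frac\Delta n+e_0\le\int_0^tL\big(\Phi(s(\tau)),v(\tau)\big)\,d\tau.\tag{12}$$

We use the variational form of the chain rule, which avoids constructing a process. Let $g(m,\cdot)$ be a test function for each $m$, smooth and compactly supported in the Gaussian model. Put $g_\tau=\log K_{t-\tau}e^g$.

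In the Gaussian model, $\partial_\tau g_\tau=-\frac12\operatorname{tr}\nabla^2g_\tau-\frac12|\nabla g_\tau|^2$. Let $\mu$ be the conditional density of $\mathbf Z_\tau$ given $M$. Integrating by parts and completing the square,

$$\frac d{d\tau}Eg_\tau(M,\mathbf Z_\tau)=E\Big[-\frac{v-1}2\langle\nabla\log\mu,\nabla g_\tau\rangle-\frac12|\nabla g_\tau|^2\Big]\le\frac{(v-1)^2}8J(\mathbf Z_\tau|M)=nL(\Phi,v).\tag{13}$$

In the binary model, let $\nabla_ig$ be the change in $g$ when the $i$th sign is flipped. For all but finitely many $\tau$,

$$\frac d{d\tau}Eg_\tau(M,\mathbf Z_\tau)=\frac12\sum_iE\big[v\nabla_ig_\tau-e^{\nabla_ig_\tau}+1\big]\le nL(\Phi,v).\tag{14}$$

To see the inequality, condition on $M$ and on the coordinates other than $i$. Then $\nabla_ig_\tau=\xi Z_{\tau,i}$ for a fixed $\xi$, and $Z_{\tau,i}$ has some mean $b$. The conditional expectation of the bracket is $vb\xi-\cosh\xi-b\sinh\xi+1\le2L(\phi(b),v)$. Now average, using Lemma B.2(ii).

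Integrating (13) or (14) gives

$$Eg(M,\mathbf Y)-E\log K_te^g(M,\mathbf X)\le n\int_0^tL(\Phi,v)\,d\tau.\tag{15}$$

In the Gaussian model, (15) extends to smooth $g$ for which $g$ and $\log K_te^g$ grow at most quadratically. To see this, multiply $g$ by cutoff functions and use dominated convergence. The logarithmic term stays between $-K_t|g|$ and $\log(1+K_te^g)$.

Apply (15) to $g(m,\mathbf y)+\sum_if_2(y_i)$, where $g$ is again a test function. By (7),

$$Eg(M,\mathbf Y)-E\log E_Q[e^{g(M,\mathbf Y)}\mid\mathbf X]+ne_0\le n\int_0^tL(\Phi,v)\,d\tau.$$

The law of $\mathbf X$ is the same under both hypotheses. So, by Jensen's inequality, the left side can only decrease if we condition on $M$ instead of $\mathbf X$. The supremum over $g$ is then $\Delta+ne_0$, by the Donsker–Varadhan formula. This proves (12).

Next we show that the base model satisfies

$$\int_0^tL(\Phi_0,v)\,d\tau\le\mathcal E(\beta)+e_0.\tag{16}$$

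We exhibit functions $g_\tau(u,x)$ with $e^{g_0}=K_te^{g_t}$ that give equality in (13) or (14), with $n=1$ and $U$ in place of $M$.

*Gaussian model.* Take $g_\tau=\frac12\gamma(x-\beta u)^2+\delta$, where $\dot\delta=-\gamma/2$ and

$$\gamma=\frac{v-1}{2(d_X+s)}=\frac\nu{2(v+1)}.$$

The two expressions agree by (9), which also gives $v>-1$. The first expression gives equality in (13). The second, with $\dot v=\nu/2$, gives $\dot\gamma=-\gamma^2$. Hence $e^{g_\tau}=K_{t-\tau}e^{g_t}$.

*Binary model.* Take $g_\tau=-\frac12\xi ux+\delta$, where $\dot\delta=(1-\cosh\xi)/2$ and $\xi=\omega-z$. Here $\tanh z=b=\beta\kappa$ and $\sinh\omega=-\dot b\cosh z$. This $\xi$ is the maximizer in the definition of $L$, so (14) is an equality. We have $\dot z=-\sinh\omega\cosh z$. Also $\tanh\omega=-\dot b/k$ by (10), and $\ddot b=b$, so $\dot\omega=-\sinh z\cosh\omega$. Therefore $\dot\xi=\sinh\xi$. This is the backward equation $\partial_\tau g_\tau=-\frac12(e^{\nabla g_\tau}-1)$, so again $e^{g_\tau}=K_{t-\tau}e^{g_t}$.

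In both models, the left side of (16) thus equals $E[g_t(U,Y)-g_0(U,X)]$. This mean is unchanged under the minimizer $\tilde P$ of (1). By the Donsker–Varadhan inequality and (7), it is at most $KLD(\tilde P\|P_{UX}K_t)=\mathcal E(\beta)+e_0$. This proves (16).

### B.5 Comparison with the base model

By concavity,

$$L(\Phi,v)\le L(\Phi_0,v)+\partial_\Phi L(\Phi_0,v)(\Phi-\Phi_0).$$

The term $\partial_\Phi L(\Phi_0,v)\Phi_0$ lies between $0$ and $L(\Phi_0,v)$, so it is integrable. Change variables from $\tau$ to $s$. The rising part of the schedule contributes the weight $w(s)$ on $(0,\bar s)$. By Lemma B.2(i), the falling part contributes $1+w(s)$ on $(s_0,\bar s)$. Hence (12) and (16) give

$$\frac\Delta n-\mathcal E(\beta)\le\int_0^{\bar s}W(\Phi-\Phi_0)\,ds,\qquad W=w+(1+w)\mathbf 1_{\{s>s_0\}}.\tag{17}$$

By Lemma B.2(iii), $W$ is nonnegative and nondecreasing on $(0,\bar s)$.

Let $\sigma=\inf\{s>0:\Phi(s)\le\Phi_0(s)\}$. By (8), $\sigma<s_*$. By Lemma B.1, $\Phi-\Phi_0$ is positive before $\sigma$ and nonpositive after it. If $\sigma=0$, the integrand in (17) is nonpositive. Otherwise,

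$$\int_0^{\bar s}W(\Phi-\Phi_0)\,ds\le\int_0^{s_*}W(\Phi-\Phi_0)\,ds\le W(\sigma)\int_0^{s_*}(\Phi-\Phi_0)\,ds\le0.$$

This proves part (a), and part (b) in the binary model.

### B.6 Part (b) in the Gaussian model

We return to the original scale, with $\rho_1\le0\le\rho_0$. Then $a\le0$ and $r\le0$ in Lemma 2.1. Since $h(\mathbf X|M)=h(\mathbf X)-H(M)$, the hypothesis and the conditional entropy power inequality give

$$h(\mathbf X|M)\ge\tfrac n2\log(2\pi e\,d_X),\qquad h(\mathbf Y|M)\ge\tfrac n2\log(2\pi e\,d_Y).\tag{18}$$

We use the dimensional Talagrand inequality (Bakry et al., 2012; Bai et al., 2023). It states that a random vector $\mathbf Z$ in $\mathbb R^n$ with finite entropy and finite second moment can be coupled with a standard normal vector $\mathbf G$ so that

$$E\langle\mathbf Z,\mathbf G\rangle\ge n\exp\{(h(\mathbf Z)-h(\mathbf G))/n\}.$$

Let $(\mathbf G,\mathbf G')$ have i.i.d. $r$-correlated coordinates and be independent of $M$. Given $M=m$, use these couplings to generate $\tilde{\mathbf X}\sim P_{\mathbf X|m}$ from $\mathbf G$ and $\tilde{\mathbf Y}\sim P_{\mathbf Y|m}$ from $\mathbf G'$, with independent additional randomness. Then $\tilde{\mathbf X}$ is encoded as $M$, so (5) applies. Data processing gives $I(\tilde{\mathbf X};\tilde{\mathbf Y}|M)\le nC(r)$.

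Put $\alpha=E\langle\tilde{\mathbf X},\mathbf G\rangle/n$ and $\alpha'=E\langle\tilde{\mathbf Y},\mathbf G'\rangle/n$. By (18) and Jensen's inequality, $\alpha\ge\sqrt{d_X}$ and $\alpha'\ge\sqrt{d_Y}$.

The residual $\tilde{\mathbf X}-\alpha\mathbf G$ is orthogonal in $L^2$ to $\mathbf G$. It is independent of $\mathbf G'-r\mathbf G$, so it is orthogonal to $\mathbf G'$ as well. The same holds for $\tilde{\mathbf Y}-\alpha'\mathbf G'$. By the Cauchy–Schwarz inequality,

$$\tfrac1nE\langle\tilde{\mathbf X},\tilde{\mathbf Y}\rangle\le r\alpha\alpha'+\sqrt{(1-\alpha^2)(1-\alpha'^2)}\le r\sqrt{d_Xd_Y}+\beta^2\rho_0.$$

As in (2), the right side of (5) equals

$$I(M;\mathbf Y)-nC(\rho_1)+I(\tilde{\mathbf X};\tilde{\mathbf Y}|M)+a\big(n\rho_1-E\langle\tilde{\mathbf X},\tilde{\mathbf Y}\rangle\big).$$

By (18), $I(M;\mathbf Y)\le nC(\beta\rho_0)$. Since $a\le0$, the whole expression is at most $n$ times (3).

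### B.7 Part (c)

Let $\pi$ be the common law of $\mathbf Y$. Let $p_m$ and $q_m$ be the densities of $\mathbf Y$ given $M=m$ with respect to $\pi$, under $P$ and $Q$. Both are bounded by $1/P(M=m)$.

Let $S$ be the Markov operator that passes to a $\sqrt{\rho_1/\rho_0}$-correlated copy. It is self-adjoint in $L^2(\pi)$, and $q_m=S^2p_m$. By Jensen's inequality,

$$\int p_m\log q_m\,d\pi\ge\int p_m\,S(\log Sp_m)\,d\pi=\int Sp_m\log Sp_m\,d\pi\ge0.$$

Hence $\Delta\le\sum_mP(M=m)\int p_m\log p_m\,d\pi=I(M;\mathbf Y)$. ∎

## C Proof of Theorem 3.2

**Converse.** Suppose that $H(M)\le n\mathcal R(\beta)$. We claim that $\Delta\le n\mathcal E(\beta)$. In cases (I) and (III), this follows from Theorem 3.1(b) and (a). In case (II), either the hypothesis of Theorem 3.1(a) holds, or

$$I(M;\mathbf Y)=H(M)-H(M|\mathbf Y)<n\mathcal E(\beta),$$

and then Theorem 3.1(c) applies.

For any test, data processing gives $P(\text{accept})\log(1/Q(\text{accept}))\le\Delta+\log2$. Therefore $\theta(R)\le\mathcal E(\beta)$ whenever $R<\mathcal R(\beta)$. Also, $\theta(R)\le KLD(P\|Q)$ at every rate.

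**Achievability.** Fix $R>\mathcal R(\beta)$ and a small $\epsilon>0$. Call a vector *regular* if its squared norm divided by $n$ is within $\epsilon$ of $1$. Call $\langle\mathbf u,\mathbf x\rangle/n$ the *overlap* of $\mathbf u$ and $\mathbf x$.

Draw $\lceil e^{n(C(\beta)+\epsilon)}\rceil$ independent codewords from $P_U^n$. In case (I), give them distinct labels. In the other cases, give them independent uniform labels from a set of size $\lceil e^{nR}\rceil$.

If $\mathbf X$ is regular, the encoder selects the first regular codeword whose overlap with $\mathbf X$ is within $\epsilon$ of $\beta$, and sends its label. If this is impossible, it sends a symbol that forces rejection. By the covering lemma (El Gamal and Kim, 2011), failure has vanishing probability, because the codebook rate exceeds $I(U;X)=C(\beta)$.

The test accepts when two conditions hold. First, $\mathbf Y$ is regular. Second, among the regular codewords with the received label, the largest overlap with $\mathbf Y$ is within $\epsilon$ of $\beta\rho_0$.

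Let $F$ be the event that $\mathbf Y$ is regular and that some other regular codeword with the same label has overlap at least $\beta\rho_0-\epsilon$ with $\mathbf Y$. In case (I), $F$ is empty. In the other cases, such a codeword satisfies

$$\log\frac{dP_{UY}^n}{d(P_U\times P_Y)^n}\ge n\big(C(\beta\rho_0)-O(\epsilon)\big).$$

Under either hypothesis, each codeword is independent of $\mathbf Y$, and the labels are independent of the selection. Markov's inequality and a union bound give

$$P(F),\ Q(F)\le\exp\{-n(R-C(\beta)+C(\beta\rho_0)-O(\epsilon))\}.\tag{19}$$

Under $P$, the overlap of the selected codeword with $\mathbf Y$ is $\rho_0$ times its overlap with $\mathbf X$, up to a term that vanishes in probability. Together with (19), this shows that the type I error vanishes for small $\epsilon$.

Now consider $Q$, and let $\mathbf U$ be the selected codeword. In case (III), acceptance implies that its overlap with $\mathbf Y$ is at most $\beta\rho_0+\epsilon$, and $\lambda\le0$. In cases (I) and (II), acceptance outside $F$ implies that this overlap is within $\epsilon$ of $\beta\rho_0$. In either situation, Lemma 2.1 gives

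$$\sum_i\psi(U_i,X_i,Y_i)\ge n\big(\mathcal E(\beta)-O(\epsilon)\big).$$

Since $\tilde P_{UX}=P_{UX}$, we have $\int e^{\psi(u,x,y)}Q(dy|x)=1$ for all $u,x$. By Markov's inequality, given $\mathbf X$ and the codebook, the last event has probability at most $e^{-n(\mathcal E(\beta)-O(\epsilon))}$. In case (II), the same bound holds for $Q(F)$, by (19) and (6).

Some fixed codebook and labelling have both error probabilities at most three times their averages. Letting $\epsilon\to0$ gives $\theta(R)\ge\mathcal E(\beta)$ whenever $R>\mathcal R(\beta)$.

The theorem now follows from the continuity of $\mathcal E$ and the strict monotonicity of $\mathcal R$. ∎

## D Proofs of the corollaries

**Corollary 4.1.** The $xy$ terms cancel, so $\log(dQ/dQ^\star)=f(x)+g(y)$ for some integrable $f$ and $g$. Since $P$ and $Q$ have the same marginals, $E_P[f+g]=KLD(Q\|Q^\star)$.

Take any test against $Q$ and make it reject also when $n^{-1}\sum f(X_i)<E_Pf-\epsilon$ or $n^{-1}\sum g(Y_i)<E_Pg-\epsilon$. This needs one more message symbol, and the type I error still vanishes. On the new acceptance region,

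$$\frac{d(Q^\star)^n}{dQ^n}\le e^{-n(E_P[f+g]-2\epsilon)}.$$

This proves the lower bound. Exchanging $Q$ and $Q^\star$ proves the upper bound. ∎

**Corollary 5.1.** Put $\rho_0=\rho$ and choose $\beta$ with $C(\beta)-C(\beta\rho)=R$. Theorem 3.1(a) gives $\Delta\le n\mathcal E(\beta)$ for all $\rho_1$ near $\rho$. Apply Fatou's lemma to the nonnegative integrand $p\log(p/q)-p+q$ of $\Delta$. This gives

$$\liminf_{\rho_1\to\rho}\frac{\Delta}{(\rho_1-\rho)^2}\ge\frac{\mathcal I(\rho)}2.$$

Let $c=E_{\tilde P}[XY]$ at the minimizer. By (2) and the envelope theorem, $\partial\mathcal E/\partial a=\rho_1-c$. Both $\mathcal E$ and this derivative vanish at $\rho_1=\rho$, where $\tilde P=P_{UXY}$. Hence

$$\frac{\mathcal I(\rho)}n\le C''(\rho)-C''(\rho)^2\,\frac{dc}{da}.$$

In the Gaussian model, $C''(\rho)=(1+\rho^2)/(1-\rho^2)^2$. At $\rho_1=\rho$ we have $r^2=\rho^2d_X/d_Y$ and $d_Y/d_X=e^{2R}$. Therefore

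$$\frac{dc}{da}=d_Xd_Y\,\frac{(1-r^2)^2}{1+r^2}=\frac{(1-\rho^2)^2}{e^{2R}+\rho^2}.$$

In the binary model, $C''(\rho)=1/(1-\rho^2)$. Differentiating (4) at $c=\rho_1=\rho$ gives $dc/da=(1-\beta^2)(1-\rho^2)$. Substituting these values proves both bounds. ∎
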